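\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand\R{\mathbb{R}}
\renewcommand\P{\mathbb{P}}
\newcommand\Sc{\mathcal{S}}
\newcommand\X{\mathcal{X}}
\newcommand\T{\mathcal{T}}
\newcommand\Hc{\mathcal{H}}
\newcommand\Lc{\mathcal{L}}
\newcommand\jp[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title{The concentration times of viscous incompressible flows\footnote{{\it Keywords:} Navier--Stokes, far field, spatial spreading, rapidly decreasing solutions, complex time, Blaschke condition. {\it Mathematics subject classification:} 76D05, 35Q30.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
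\maketitle

\begin{abstract}
We determine, in every dimension $d\ge2$, the sets $\T$ of times at which a global unforced Navier--Stokes flow with Schwartz datum can decay faster than $|x|^{-d-1}$: either $\T=(0,\infty)$, or $\sum_{t\in\T}t/(1+t^2)<\infty$. For each such set we construct a nonzero flow such that: (i) at every time in $\T$ the velocity belongs to the Schwartz class; (ii) at every other positive time it has size $|x|^{-d-1}$ in all directions. In particular, there are nonzero three-dimensional flows that are rapidly decreasing for all time.
\end{abstract}

\section{Introduction}

The pressure of an incompressible fluid acts at a distance, and a well localized velocity field normally acquires an algebraic tail as soon as it starts to move. Brandolese~\cite{B09} discovered that the leading term of this tail can disappear at later instants and then come back. It is natural to ask at which instants this can happen, and how much of the tail can disappear. This paper answers both questions.

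\subsection{Statement of the main result}

We consider, in $\R^d$ with $d\ge2$, the system
\begin{equation}\label{NS}
\partial_tu+\P\nabla\cdot(u\otimes u)=\Delta u,\qquad \nabla\cdot u=0,\qquad u(x,0)=a(x),
\end{equation}
where $\P$ is the Leray projector. A \emph{global strong solution} is a real solution that is bounded on $\R^d\times[0,\infty)$ and belongs to $C([0,\infty),H^l)$ for all $l$. If $a$ is in the Schwartz class $\Sc$, then $u(x,t)=O(|x|^{-d-1})$, and generically no better~\cite{BM,BV}. We call $t>0$ a \emph{concentration time} if $u(x,t)=o(|x|^{-d-1})$ as $|x|\to\infty$.

The main theorem of~\cite{B09} concerns $d=2,3$ and finitely many given times. It provides a flow which, at some instant near each of them, is $O(|x|^{-d-2})$, and at another nearby instant has size $|x|^{-d-1}$ in almost every direction. Farwig, Schulz and Yamazaki~\cite{FSY} found a similar effect for the Boussinesq system.

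A related question, raised by Dobrokhotov and Shafarevich~\cite{DS} (see~\cite{B04}), is whether a nonzero flow in $\R^3$ can stay rapidly decreasing, as planar flows with radial vorticity can. Icosahedral symmetry gives the rate $|x|^{-8}$~\cite{B04}. In May 2026 Brandolese and Pageard~\cite{BP} reported that no faster three-dimensional example was known, and they reached all algebraic rates by means of an external force. The invariant manifolds of Gallay and Wayne~\cite{GW} give fast decay in time, but not in space.

\begin{theorem}\label{th1}
Let $d\ge2$ and $\T\subset(0,\infty)$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\T$ is the set of concentration times of a global strong solution with datum in $\Sc$.
\item[(ii)] Either $\T=(0,\infty)$, or
\begin{equation}\label{bla}
\sum_{t\in\T}\frac{t}{1+t^2}<\infty .
\end{equation}
\item[(iii)] There is a nonzero global strong solution with datum in $\Sc$ such that $u(\cdot,t)\in\Sc$ for all $t\in\T$, while for every other $t>0$ and all large $|x|$,
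\[
c(t)|x|^{-d-1}\le|u(x,t)|\le C(t)|x|^{-d-1},\qquad c(t)>0 .
\]
Moreover $\|u(t)\|_{H^l}\le C_le^{-t}$ for all $l$.
\end{enumerate}
\end{theorem}

Thus the times are attained exactly, and they may accumulate at $0$ and at $\infty$. The choice $\T=(0,\infty)$, $d=3$, answers the question of~\cite{DS} in the affirmative.

\subsection{Prescribing the whole far field}

For each $n\ge2$ fix a basis of the real harmonic polynomials that are homogeneous of degree $n$, orthonormal on the unit sphere. Let $\Hc$ be the union of these bases. For $H\in\Hc$ we always write $n=\deg H$ and $m=n-2$, and we put
\[
U_H(x)=-\frac1{2n+d-2}\,\nabla\frac{H(x)}{|x|^{2n+d-2}} .
\]
The notation $u\sim\sum c_HU_H$ means that $u-\sum_{n\le n_0}c_HU_H=O(|x|^{-d-n_0})$ for every $n_0$. Localized flows are known to have expansions of this kind, see~\cite{BV,KR,MT,CQX}. We show that all the coefficients can be prescribed, for all time.

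\begin{theorem}\label{th2}
Let $d\ge2$. For each $H\in\Hc$, let $F_H$ be the Laplace transform of a real function of $\Sc(\R)$ supported in $[3,\infty)$. For every small enough $\epsilon\ge0$ there is a nonzero global strong solution such that, for all $t\ge0$, the vorticity belongs to $\Sc$, $\|u(t)\|_{H^l}\le C_le^{-t}$ for all $l$, and
\[
u(\cdot,t)\sim\epsilon\sum_{H\in\Hc}F_H(t)\,U_H .
\]
Whenever all the numbers $\epsilon F_H(t)$ vanish, $u(\cdot,t)\in\Sc$.
\end{theorem}

The starting point of the proof comes from~\cite{B09}: for a superposition of modulated waves, the quadratic approximation of a far-field coefficient is a Laplace transform that one can design. To cancel the higher order terms exactly, we must know that they are Laplace transforms too. We therefore solve~\eqref{NS} on the \emph{imaginary} time axis, where it is a quadratic Schr\"odinger system. There we use Klainerman's vector fields and null forms~\cite{K} and the smoothing estimates of Kenig, Ponce and Vega~\cite{KPV}. (See~\cite{De,GMS} for scalar quadratic Schr\"odinger equations, and~\cite{Lei} for null structures due to incompressibility.) Low frequencies are treated as in the Lyapunov--Perron construction of stable manifolds. The errors in the coefficients are then removed by adding smaller and smaller waves, further and further away, in the spirit of Nash's iteration~\cite{N,DLS}.

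\subsection{Notations}

We write $\jp x=(1+|x|^2)^{1/2}$ and $\widehat f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$. The norm $\|\cdot\|_2$ is taken in $x$ for functions of $(x,\tau)$. For a vector field $u$ and a matrix field $\psi$, we set $(\curl u)_{jk}=\partial_ku_j-\partial_ju_k$ and $(\dv\psi)_j=\sum_k\partial_k\psi_{jk}$. Thus $\P=\dv\Delta^{-1}\curl$. The vorticity is $\omega=\curl u$.

Imaginary time is $t=i\tau$, $\tau\in\R$. We use the operators
\[
\Lc=\partial_\tau-i\Delta,\qquad J=x+2i\tau\nabla,\qquad \Omega_{jk}=x_j\partial_k-x_k\partial_j,\qquad S=x\cdot\nabla+2\tau\partial_\tau .
\]
On tensors, $\Omega_{jk}$ acts as a Lie derivative. This differs from the componentwise action by a constant matrix, which does not affect the estimates. The symbol $Z^\alpha$ denotes a product of $|\alpha|$ fields among the $\partial_j$ and $\Omega_{jk}$, and $\Gamma^\alpha$ a product in which $S$ is also allowed. We put $|Z^{\le l}f|=\sum_{|\alpha|\le l}|Z^\alpha f|$.

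A function of polynomial growth in $\tau$ has \emph{spectrum $\ge\ell$} if it is a superposition of the $e^{-i\lambda\tau}$ with $\lambda\ge\ell$, in the sense of distributions. This property is preserved by $\Gamma^\alpha$ and by multiplication by $\tau$. For a product, the lower bounds add.

\section{Restrictions on the concentration times}

\subsection{The far-field asymptotics}

Let $H$ be a harmonic polynomial, homogeneous of degree $n\ge1$. The antisymmetric matrix $A^H_{jk}=(x_k\partial_jH-x_j\partial_kH)/(n+d-2)$ has harmonic entries, and $\dv A^H=\nabla H$. If $\omega\in\Sc$, define
\[
\mu_H=-\frac12\int\omega:A^H\,dx,\qquad M_H=-\int(\omega u)\cdot\nabla H\,dx .
\]
The vorticity solves
\begin{equation}\label{vort}
\partial_t\omega=\Delta\omega-\curl(\omega u).
\end{equation}
For a strong solution with datum in $\Sc$, weighted energy estimates for this linear equation in $\omega$ show that $\omega(t)\in\Sc$. Integration by parts gives $\mu_H(0)=0$ and $\mu_H'=M_H$. Since $\omega u=u\cdot\nabla u-\frac12\nabla(u\cdot u)$, we have $M_H=0$ if $n=1$, and $M_H=\int u\otimes u:\nabla^2H$ if $n=2$.

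The next lemma is a form of the known multipole expansion.

\begin{lemma}\label{far}
Let $u\in L^2$ be divergence-free, with $\omega\in\Sc$ and $\mu_H=0$ for linear $H$. Then $u\sim\sum_{H\in\Hc}\mu_HU_H$. If all the $\mu_H$ vanish, then $u\in\Sc$.
\end{lemma}

\begin{proof}
The function $q=\Delta(x\cdot u)=\sum x_j\partial_k\omega_{jk}$ is in $\Sc$. It satisfies $\int q=0$ and $\int qH=-(n+d-2)\mu_H$. No nonzero polynomial lies in $\jp xL^2$, so $x\cdot u$ is the Newtonian potential of $q$. Expanding the Newtonian kernel in spherical harmonics, we find that $x\cdot u$ has the asymptotic series
\[
\sum_{H\in\Hc}\frac{n+d-2}{2n+d-2}\,\mu_H\frac{H}{|x|^{2n+d-2}}=\sum_{H\in\Hc}\mu_H\,x\cdot U_H,
\]
which can be differentiated term by term. Let $g=u+x\cdot\nabla u=\nabla(x\cdot u)+\omega x$. Then $\frac d{ds}(su(sx))=g(sx)$ is integrable at infinity, and the limit of $su(sx)$ is zero because $u\in L^2$. Hence $u(x)=-\int_1^\infty g(sx)\,ds$. The same formula recovers $U_H$ from $\nabla(x\cdot U_H)$, and both claims follow.
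\end{proof}

\subsection{The Blaschke condition}

We prove that (i) implies (ii) in Theorem~\ref{th1}. By Lemma~\ref{far}, $\T$ is the set of common zeros of the $\mu_H$ with $n=2$. If $\T\ne(0,\infty)$, fix one of these functions that is not identically zero.

Wiegner's theorem~\cite{W} gives $\|u(s)\|_2\lesssim(1+s)^{-(d+2)/4}$, since $e^{s\Delta}a$ obeys this bound. The inequalities $\frac d{dt}\|\nabla^lu\|_2^2+\|\nabla^{l+1}u\|_2^2\le C\|u\|_\infty^2\|\nabla^lu\|_2^2$ then give $\|u(s)\|_{H^d}\lesssim(1+s)^{-1}$.

Following Foias and Temam~\cite{FT}, we solve the frequency-truncated equations in complex time. On a ray $t=s+re^{i\theta}$ with $|\theta|<\pi/2$, the energy estimate is
\[
\frac d{dr}\|u\|_{H^d}^2\le\frac C{\cos\theta}\|u\|_{H^d}^4 .
\]
Removing the truncation, we see that $u$ is holomorphic and bounded in $H^d$ on the union of the discs
\[
|t-s|^2<c(1+s)^2\re(t-s),\qquad s\ge0 .
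\]
So $M_H$ is bounded and holomorphic there, and $\mu_H$ is analytic on $(0,\infty)$. Blaschke's theorem in the disc with $s=0$ gives $\sum_{t\in\T,\,t\le1}t<\infty$.

Taking $s=\frac12\re t$ shows that the union contains the region $8|t|^2<c(\re t)^3$. For $A$ large, $g(z)=z+A+A(1+z)^{3/4}$ maps the half-plane $\re z>0$ into this region, because $\re g\gtrsim A|1+z|^{3/4}$ and $|g|\le3A|1+z|$. Since $M_H(g)g'$ is bounded, $\mu_H(g(z))/(1+z)$ extends from $z>0$ to a bounded holomorphic function in the half-plane. As $g(z)/z\to1$ for $z\to+\infty$, Blaschke's theorem gives $\sum_{t\in\T,\,t>1}1/t<\infty$. This proves~\eqref{bla}.

\section{Flows with a prescribed far field}

\subsection{The flow map in imaginary time}

We look for $v(x,\tau)=u(x,i\tau)$ in the form $v=\dv\psi$, where $\psi$ is a complex antisymmetric matrix. It suffices to solve $\Lc\psi=-i\Delta^{-1}\curl V(\psi,\psi)$, where
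\[
V(f,g)=\tfrac12\bigl(\dv f\cdot\nabla\dv g+\dv g\cdot\nabla\dv f\bigr).
\]
This expression is a divergence, so $\|V(f,g)\|_{\dot H^{-1}}\lesssim\||\nabla f||\nabla g|\|_2$. It is also a sum of null forms, since $\dv f\cdot\nabla h=\sum_{j<k}(\partial_kf_{jk}\partial_jh-\partial_jf_{jk}\partial_kh)$. In each of these the product of the two radial derivatives cancels. Therefore
\begin{equation}\label{null}
\jp x\,|\Gamma^\alpha V(f,g)|\lesssim\sum_{|\beta|+|\gamma|\le|\alpha|+3}|\Gamma^\beta f|\,|\Gamma^\gamma g|,
\end{equation}
and likewise with $Z$ in place of $\Gamma$.

Fix a smooth radial $\chi(\xi)$, equal to $1$ for $|\xi|^2\le3/2$ and to $0$ for $|\xi|^2\ge7/4$. Fix a smooth $\vartheta(\lambda)$, equal to $0$ on $[-1,1.8]$ and to $1$ outside $(-2,1.9)$. Both are real. Set $G=G_{\rm hi}+G_{\rm lo}$, where
\[
G_{\rm hi}F=i\int_0^\tau e^{i(\tau-\sigma)\Delta}(1-\chi(D))F(\sigma)\,d\sigma
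\]
and $G_{\rm lo}$ is the space-time multiplier $\chi(\xi)\vartheta(\lambda)/(|\xi|^2-\lambda)$. The kernel of $G_{\rm lo}$ and its $x$-derivatives are bounded and rapidly decreasing in $(x,\tau)$. If $F$ has spectrum $\ge2$, then $\Lc GF=iF$ and $GF$ has spectrum $\ge3/2$. We shall solve
\begin{equation}\label{IE}
\psi=y+B(\psi,\psi),\qquad B(f,g)=-G\Delta^{-1}\curl V(f,g),\qquad \Lc y=0 .
\end{equation}
The fields $Z$ act on $B$ by the Leibniz rule. For $S$ there is one more term, in which the two cut-offs $1-\chi$ and $\chi$ are differentiated by $-\xi\cdot\nabla_\xi$. We call \emph{variants} of $B$ the operators obtained by repeating this. All our bounds for $B$ hold for its variants, with the same proofs. The simplest bound is
\begin{equation}\label{easy}
\|B(f,g)(\tau)\|_2\lesssim\int_{|\sigma|\le|\tau|}\|V(f,g)\|_{H^{-1}}\,d\sigma+\int\jp{\tau-\sigma}^{-10}\,\bigl\||\nabla f||\nabla g|\bigr\|_2\,d\sigma .
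\end{equation}

On functions with spectrum $\ge1$, the operator $\partial_\tau$ is inverted by the multiplier $i\vartheta(2\lambda)/\lambda$. Its kernel $\mathsf k(\tau)$ is bounded and rapidly decreasing. For such functions,
\begin{equation}\label{inv}
f=\mathsf k*(i\Delta f+\Lc f),\qquad \tau f=\mathsf k*\bigl(f+\tfrac12Sf-\tfrac12x\cdot\nabla f\bigr).
\end{equation}
Our decay estimates use the weight
\[
\varrho(x,\tau)=\jp\tau^{1/2}(\jp\tau+|x|)^{-3/2}\le(\jp\tau+|x|)^{-1}.
\]

\begin{lemma}\label{dec}
Let $f$ have spectrum $\ge1$, and suppose that $\|\Gamma^\alpha f\|_2+\jp\tau\|\Lc\Gamma^\alpha f\|_2\le1$ for all $\tau$ and $|\alpha|\le d+8$. Then
\[
\|J\nabla f\|_2\lesssim1,\qquad |\nabla f|\lesssim\varrho,\qquad |f|\lesssim\jp x\jp\tau^{-1}\varrho\lesssim\jp\tau^{-1}.
\]
\end{lemma}

\begin{proof}
We argue componentwise. The vector field $Jf$ has divergence $(d+S-2\tau\Lc)f$, and its curl has entries $\Omega_{jk}f$. Its gradient is a priori in $\jp xL^2$, a space containing no nonzero polynomial. So the div-curl estimate gives $\|J\nabla f\|_2\lesssim1$. The same holds for $\Gamma^\alpha f$ with $|\alpha|\le d+6$.

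Sobolev's inequality on spheres and integration along rays give
\[
|x|^{d-1}|g(x)|^2\lesssim\sum_{|\beta|\le d}\|\Omega^\beta g\|_2\|\nabla\Omega^\beta g\|_2 .
\]
Applying this to $e^{-i|x|^2/4\tau}g$, we may replace $\nabla$ by $J/2\tau$. Thus, for $|x|\ge1$ and $|\alpha|\le6$,
\[
|\nabla\Gamma^\alpha f|+|\Lc\Gamma^\alpha f|\lesssim(|x|\jp\tau)^{-1/2},\qquad |J\nabla f|\lesssim|x|^{-1/2}.
\]
By the first identity in~\eqref{inv}, $|\Gamma^\alpha f|\lesssim(|x|\jp\tau)^{-1/2}$ for $|x|\ge1$ and $|\alpha|\le5$. For $|x|\le1$ these functions are bounded. Each use of the second identity in~\eqref{inv} gains a factor $\jp x/\jp\tau$ at the price of one vector field. Using it twice, we get $|f|+|\nabla f|\lesssim\jp x\jp\tau^{-2}$ for $|x|\le\jp\tau$, which proves the lemma in that region. For $|x|\ge\jp\tau$ the bound on $f$ is already proved, and
$|x||\nabla f|\le|J\nabla f|+2|\tau||\nabla^2f|\lesssim\jp\tau^{1/2}|x|^{-1/2}$.
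\end{proof}

Let $T$ run through $1,2,4,\dots$, and put $I_1=[-1,1]$ and $I_T=\{T/2<|\tau|\le T\}$ for $T\ge2$. For a positive weight with $\sqrt2\,\Theta(T)\le\Theta(2T)\le8\Theta(T)$, define
\[
\|f\|_\Theta=\sup_T\frac1{\Theta(T)}\Bigl(\sup_{I_T}\|f\|_2+\|\varrho^{1/2}\nabla f\|_{L^2(\R^d\times I_T)}\Bigr),\qquad
\|f\|_{l,\Theta}=\sum_{|\alpha|\le l}\|Z^\alpha f\|_\Theta .
\]
Since $\varrho\le\jp\tau^{-1}$,
\begin{equation}\label{emb}
\|f\|_{l,\Theta}\lesssim\sup_T\Theta(T)^{-1}\sup_{I_T}\|Z^{\le l+1}f\|_2 .
\end{equation}
Let $\Theta_0(T)=T^{1/2}$ and $k_0=10d+100$. We denote by $\X$ the Banach space of antisymmetric matrix fields with spectrum $\ge1$ and finite norm
\[
\|f\|_\X=\sum_{|\alpha|\le k_0}\|\Gamma^\alpha f\|_{\Theta_0}+\sum_{|\alpha|\le k_0-5}\sup_\tau\|\Gamma^\alpha f\|_2+\sum_{|\alpha|\le k_0-6}\sup_\tau\jp\tau\|\Lc\Gamma^\alpha f\|_2 .
\]
If $f\in\X$, Lemma~\ref{dec} applies to $\Gamma^\alpha f$ for $|\alpha|\le k_0/2$.

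We recall the smoothing estimates of~\cite{KPV} (see also~\cite[Chapter 4]{LP}). For each $j$, with the inner norm taken in $\tau$ and the other space variables,
\begin{equation}\label{kpv}
\bigl\||\partial_j|^{1/2}e^{i\tau\Delta}f\bigr\|_{L^\infty_{x_j}L^2}\lesssim\|f\|_2,\qquad
\Bigl\|\partial_j\int_0^\tau e^{i(\tau-\sigma)\Delta}F\,d\sigma\Bigr\|_{L^\infty_{x_j}L^2}\lesssim\|F\|_{L^1_{x_j}L^2}.
\end{equation}
On $I_T$ the weight $\varrho$ is comparable to $\varrho_T=T^{1/2}(T+|x|)^{-3/2}$. The latter is dominated by a function of $x_j$ alone, with integral $4$. Hence
\begin{equation}\label{wt}
\|\varrho_T^{1/2}F\|_{L^2_{x,\tau}}\le2\|F\|_{L^\infty_{x_j}L^2},\qquad \|F\|_{L^1_{x_j}L^2}\le2\|\varrho_T^{-1/2}F\|_{L^2_{x,\tau}} .
\end{equation}
In particular, if $\Lc y=0$ and $y$ has spectrum $\ge1$, then
\begin{equation}\label{free}
\|y\|_\X\lesssim\sum_{|\alpha|\le k_0+1}\|\Gamma^\alpha y(0)\|_2 .
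\end{equation}

\begin{lemma}\label{bil}
Uniformly in $\Theta$, we have $\|B(f,g)\|_\Theta\lesssim\|\varrho^{-1}\nabla f\|_{L^\infty_{x,\tau}}\|g\|_\Theta$. Moreover $B$ is bounded from $\X\times\X$ to $\X$.
\end{lemma}

\begin{proof}
Normalize the right-hand side of the first estimate to $1$, and put $F=\Delta^{-1}\curl V(f,g)$. This is a singular integral of products $\nabla f\,\nabla g$. The $\varrho_T^{-1}$ are Muckenhoupt $A_2$ weights, uniformly in $T$, since $3/2<d$. Therefore
\[
\|\varrho_T^{-1/2}F\|_{L^2(\R^d\times I_T)}\lesssim\Theta(T),
\]
and the same holds for $(1-\chi(D))F$. On $I_T$, the function $G_{\rm hi}F$ depends only on the pieces $F\mathbf 1_{I_{T'}}$ with $T'\le T$. By~\eqref{kpv} and~\eqref{wt}, each piece contributes $O(\Theta(T'))$ to the weighted norm of the gradient. By the dual of the first estimate in~\eqref{kpv}, it contributes the same amount in $L^\infty\dot H^{1/2}$, which controls $L^\infty L^2$ at frequencies $|\xi|\ge1$. The sum over $T'$ is $O(\Theta(T))$. For $G_{\rm lo}F$ we use the decay of the kernel, the bound $\varrho\le1$, and~\eqref{emb}.

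Now let $\|f\|_\X=\|g\|_\X=1$. Then $\Gamma^\alpha B(f,g)$ is a sum of variants of $B$ applied to $(\Gamma^\beta f,\Gamma^\gamma g)$, with $|\beta|+|\gamma|\le|\alpha|$. Lemma~\ref{dec} always applies to one of the two arguments. So the first part of the $\X$ norm is bounded by what we have just proved. The third part is bounded because $\||\nabla\Gamma^\beta f||\nabla\Gamma^\gamma g|\|_2\lesssim\jp\tau^{-1}$ for $|\beta|+|\gamma|\le k_0-6$.

For the second part, \eqref{null} gives $\|\jp x\Gamma^\alpha V(f,g)\|_2\lesssim\jp\tau^{-1}\jp\tau^{1/2}$ for $|\alpha|\le k_0-4$. By the second identity in~\eqref{inv}, $\|\Gamma^\alpha V(f,g)\|_2\lesssim\jp\tau^{-3/2}$ for $|\alpha|\le k_0-5$. This is integrable in $\tau$, which bounds the $G_{\rm hi}$ terms. The $G_{\rm lo}$ terms are bounded as in~\eqref{easy}.
\end{proof}

Consequently there is $\epsilon_0\in(0,1)$, depending only on $d$, with the following properties. For $\|y\|_\X<4\epsilon_0$, the Picard series of~\eqref{IE} converges geometrically to a solution $\psi=\Psi(y)$. The map $\Psi$ is holomorphic, and $\|\Psi(y)\|_\X\le2\|y\|_\X$. Finally, the Neumann series of
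\begin{equation}\label{res}
\mathcal R_\psi=(I-2B(\psi,\cdot))^{-1}
\end{equation}
converges, with operator norm at most $2$, in $\X$ and for all the norms $\|\cdot\|_{l,\Theta}$ with $l\le d+5$.

\subsection{The localization of the vorticity}

For a divergence-free $\phi\in\Sc$ with $\supp\widehat\phi\subset\{|\xi|\ge1\}$, put $y_\phi=e^{i\tau\Delta}\Delta^{-1}\curl\phi$. We call $\phi$ a \emph{seed} if it is real and $\|y_\phi\|_\X\le2\epsilon_0$. A seed determines $\psi=\Psi(y_\phi)$, $v=\dv\psi$ and $\omega=\curl v$, which solve~\eqref{NS} and~\eqref{vort} with $\partial_t=-i\partial_\tau$.

Inspection of the Picard series shows that $\overline{\psi(x,\tau)}=\psi(x,-\tau)$. It also shows that $\psi$ has spectrum $\ge\ell$ if $\supp\widehat\phi\subset\{|\xi|^2\ge\ell\}$ with $1\le\ell\le3/2$. We write $\mu_H[\phi]$ and $M_H[\phi]=-i\partial_\tau\mu_H[\phi]$ for the moments of $v$, as functions of $\tau$. They are well defined by the next lemma.

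Given $1\le\Lambda\le N\le R$, we give the fields $\partial_j$, $\Omega_{jk}$, $S$ the costs $\Lambda$, $N$, $R$ respectively. We denote by $[\alpha]$ the product of the costs of the factors of $\Gamma^\alpha$.

\begin{lemma}\label{loc}
Let $\phi$ be a seed with $\|\Gamma^\alpha y_\phi\|_\X\le C_\alpha[\alpha]$ for all $\alpha$. Then, for all $\alpha,l,q$ and $H\in\Hc$,
\begin{align}
\|\Gamma^\alpha\psi\|_\X&\lesssim[\alpha],\label{l1}\\
\|\jp x^q\partial_\tau^l\Gamma^\alpha\omega\|_2&\lesssim\bigl(\Lambda^3(R+|\tau|)\bigr)^q\Lambda^{2l}[\alpha],\label{l2}\\
|\partial_\tau^l\mu_H[\phi]|&\lesssim\Lambda^{2l}R^{4(n+d)}\jp{\tau/R}^{-q}.\label{l3}
\end{align}
The constants depend on the indices and on $(C_\alpha)$, but not on $\Lambda,N,R$.
\end{lemma}

\begin{proof}
The term of order $k$ in the Picard series is a sum of at most $4^k$ trees, each with $k$ leaves $y_\phi$ and $k-1$ nodes $B$. Applying $\Gamma^\alpha$ to a tree gives at most $(2k)^{|\alpha|}$ terms. In each of them at most $|\alpha|$ leaves or nodes are modified. The series therefore still converges, and~\eqref{l1} follows. By Lemma~\ref{dec}, $\jp x|\Gamma^\alpha v|\lesssim[\alpha]$.

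We prove~\eqref{l2} for $l=0$ by induction on $q$. The case $q=0$ follows from~\eqref{l1}. Put $\Xi=\Lambda^3(R+|\tau|)$. The bounds of order $q$ and equation~\eqref{vort} give
\[
\|\jp x^{q+1}\Lc\Gamma^\alpha\omega\|_2\lesssim\Lambda\Xi^q[\alpha],\qquad \|\jp x^q\partial_\tau\Gamma^\alpha\omega\|_2\lesssim\Lambda^2\Xi^q[\alpha].
\]
Apply the inequality $|x||\nabla g|\lesssim|Sg|+|\tau\partial_\tau g|+|\Omega g|$ to the components of $\nabla\Gamma^\alpha\omega$. We obtain $\|\jp x^{q+1}\Delta\Gamma^\alpha\omega\|_2\lesssim\Xi^{q+1}[\alpha]$, and the first identity in~\eqref{inv} closes the induction. Next, the equation for $v$ and the algebra property of $H^d$ give $\|\partial_\tau^l\Gamma^\alpha v\|_{H^d}\lesssim\Lambda^{2l}[\alpha]$ by induction on $l$. Then~\eqref{vort} gives~\eqref{l2} for all $l$.

By homogeneity, $\int S\omega:A^H=(2\tau\partial_\tau-n-d)\int\omega:A^H$. Hence
\[
|\partial_\tau^l(\tau\partial_\tau)^q\mu_H|\lesssim\Lambda^{2l}R^q\,\Xi^{n+d}.
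\]
The case $q=0$ proves~\eqref{l3} for $|\tau|\le2R$. For $|\tau|\ge R$ we deduce $|\partial_\tau^{l+q}\mu_H|\lesssim\Lambda^{2l}R^{4(n+d)}(R/|\tau|)^{q-n-d}$. Convolving $q$ times with the rapidly decreasing kernel $\mathsf k$ gives the same bound for $\partial_\tau^l\mu_H$ when $|\tau|\ge2R$.
\end{proof}

\subsection{The construction of a correction}

Fix the functions $F_H$ of Theorem~\ref{th2}, and let $0\le\epsilon\le1$. We want a seed for which all the \emph{defects}
\[
D_H[\phi](\tau)=\epsilon F_H'(i\tau)-M_H[\phi](\tau)
\]
vanish. A small $\delta>0$ and a large integer $K_0$, depending only on $d$, will be chosen below. For an integer $K\ge K_0$ and $R\ge1$, we set
\[
\kappa=K^{-2},\qquad\Lambda=R^\kappa,\qquad N=R^\delta,
\]
and write $[\alpha]_R$ for the corresponding costs. Let $\Hc_K=\{H\in\Hc: m\le K\}$. Given constants $(C_\alpha)$, a seed is called \emph{$R$-admissible} if
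\[
\|y_\phi\|_\X\le\epsilon_0,\qquad\supp\widehat\phi\subset\{|\xi|^2\ge1+R^{-\kappa}\},\qquad\|\Gamma^\alpha y_\phi\|_\X\le C_\alpha[\alpha]_R\quad\text{for all }\alpha .
\]

\begin{lemma}\label{step}
There are constants $C_{K,\alpha}$, depending only on $d,K,\alpha$, with the following property. Given $K\ge K_0$ and $(C_\alpha)$, there is $R_*$, independent of $\epsilon$, such that the following holds for $R\ge R_*$, $r=R^{1-4\kappa}$ and $K/2\le p\le K$. Let $\phi$ be an $r$-admissible seed with
\begin{equation}\label{hyp}
\|D_H[\phi]\|_{L^2(\R)}\le r^{m-p}\qquad(H\in\Hc_K).
\end{equation}
Then there is a real divergence-free $w\in\Sc$, with $\supp\widehat w\subset\{|\xi|^2\ge1+R^{-\kappa}\}$, such that:
\begin{enumerate}
\item[(a)] $\|y_w\|_\X\le R^{-1}$, and $\|\Gamma^\alpha y_w\|_\X\le C_{K,\alpha}R^{-1}[\alpha]_R$ for all $\alpha$;
\item[(b)] $R^{-p/2+1/9}\le\|w\|_2\le R^{-p/2+1/7}$, and $\|x^\beta\partial^\gamma w\|_2\le R^{-1}$ for $|\beta|+|\gamma|\le K/5$;
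\item[(c)] $\|D_H[\phi+w]\|_{L^2(\R)}\le R^{m-p-1/8}$ for $H\in\Hc_K$;
\item[(d)] $\|D_H[\phi+w]-D_H[\phi]\|_{L^2(\R)}\le R^{m-p+1}$ if $m=K+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $X\lessapprox Y$ for $X\le CR^{c(\delta+1/K)}Y$, where $c$ depends only on $d$, and $C$ is independent of $R$, $p$, $\epsilon$ and $\phi$. This notation absorbs $\log R$, factors $\Lambda^{O(K)}$, and powers of $N$ whose exponent depends only on $d$. A quantity is \emph{negligible} if it is $O(R^{-q})$ for every $q$. Put
\[
T_0=R^{1-2\kappa},\qquad b=R^{-p/2+1/8},\qquad\text{so that}\quad R^{m-1/2}b^2=R^{m-p-1/4}.
\]

\medskip\noindent
{\bf Step 1.} \emph{Definition of $w$.}

For $H\in\Hc_K$ write $D_H[\phi](\tau)=\int e^{-2i\tau s}f_H(s)\,ds$. The function $f_H$ is real, by the symmetry of $\psi$. As $M_H$ is quadratic in $\psi$, the support of $f_H$ lies in $s\ge1+r^{-\kappa}\ge1+4/\Lambda$. We convolve $f_H$ with a real, compactly supported mollifier of width $R^{3\kappa-1}$, and cut off smoothly between $s=\Lambda^2/2$ and $s=\Lambda^2$. This gives $\widetilde f_H$, supported in $[1+2/\Lambda,\Lambda^2]$, with
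\begin{equation}\label{mol}
\|\partial_s^q\widetilde f_H\|_{L^2}\le C_{K,q}R^{(1-3\kappa)q}r^{m-p},\qquad\|\widetilde f_H-f_H\|_{L^2}\lesssim R^{-2K}.
\end{equation}
The first bound uses only~\eqref{hyp}. For the second we use~\eqref{l3} at scale $r$. The part of $f_H$ with $s\ge\Lambda^2/4$ is negligible, because $\Lambda/r^\kappa$ is a positive power of $R$. If the moments of the mollifier of orders $1,\dots,q$ vanish, the mollification error is $O(R^{4(n+d)+3-\kappa q})$. So it suffices to fix $q$ in terms of $K$ and $d$.

We use the coordinates $s=|\xi|^2$ and $\nu=\xi/|\xi|$, and denote by $\theta$ the polar angle of $(\xi_1,\xi_2)$. There are smooth real functions $\Phi$, $Y_0$ and $Y_H$ on the sphere, depending only on $K$, such that $\Phi$ vanishes near $\{\nu_1=\nu_2=0\}$ and
\begin{equation}\label{ang}
\int\Phi^2H=0,\qquad\int\Phi^2Y_HH'=\delta_{H,H'}\quad(H,H'\in\Hc_K),\qquad Y_0^2+\sum_{H\in\Hc_K}Y_H^2=\text{const}.
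\end{equation}
Indeed, take a cut-off $0\le\Phi_0\le1$ that vanishes near that set and equals $1$ outside a set of small measure. The matrix $(\int\Phi_0^2HH')$ is close to the identity, and the numbers $\int\Phi_0^2H$ are small. So $\Phi=\Phi_0(1+\sum c_HH)^{1/2}$ satisfies the first condition for suitable small $c_H$. We then take $(Y_H)$ to be the dual basis of $\Hc_K$, and define $Y_0$ by choosing the constant large.

Let $P_m(X)=\frac12((1+iX)^m+(1-iX)^m)$. Let $\widetilde P_m$ be the Taylor polynomial of $1/P_m$ at $0$, of degree $K^2$. Both have real coefficients. Set $\eta_0=0$ and
\[
\eta_H=\frac{1}{c_m\,b\,T_0^m}\,\widetilde P_m\Bigl(\frac{\partial_s}{2T_0}\Bigr)\bigl[s^{-(m+d-2)/2}\widetilde f_H\bigr],\qquad c_m=-\frac{2^{m+1}n(n-1)}{(2\pi)^d}.
\]
By~\eqref{mol},
\begin{equation}\label{eta}
\|\partial_s^q\eta_H\|_{L^2}\lessapprox bR^{-1/4}R^{(1-3\kappa)q}.
\end{equation}
Let $\gamma(s)$ be a real cut-off, equal to $1$ on $[1+2/\Lambda,\Lambda^2]$, supported in $[1+1/\Lambda,2\Lambda^2]$, with $|\gamma^{(q)}|\lesssim\Lambda^q$. Choose distinct positive multiples $N_{H,k}=O(N)$ of $\lceil N\rceil$. With $(e_k)$ the canonical basis, we define $w=w^++\overline{w^+}$ by
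\begin{equation}\label{defw}
\widehat{w^+}(\xi)=e^{-iT_0s}\,\Phi(\nu)\sum_{H\in\Hc_K\cup\{0\}}\ \sum_{k=1}^de^{iN_{H,k}\theta}\bigl(b\gamma(s)Y_H(\nu)+\eta_H(s)\bigr)(e_k-\nu_k\nu).
\end{equation}
This field is real and divergence-free, and it has the required Fourier support.

\medskip\noindent
{\bf Step 2.} \emph{Bounds on the free wave $y=y_w$.}

The fields $\partial_j$, $\Omega_{jk}$ and $x\cdot\nabla$, acting on~\eqref{defw}, cost $O(\Lambda)$, $O(N)$ and $O(T_0\Lambda^2)=O(R)$ respectively. Thus
\[
\|\Gamma^\alpha y(\tau)\|_2\lessapprox b[\alpha]_R,\qquad\|x^\beta\partial^\gamma w\|_2\lessapprox bR^{|\beta|+|\gamma|}.
\]
The constants here do not depend on $(C_\alpha)$, since only the first bound in~\eqref{mol} was used. The terms containing $\gamma(s)$ are almost orthogonal, because they oscillate at different rates in $\theta$. With~\eqref{eta}, this gives $\|w\|_2\gtrsim b$. In view of~\eqref{free}, (a) and (b) follow for $\delta$ small and $K_0,R_*$ large.

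Write $y=y'+y''$, where $y'$ contains the terms with $\gamma$ and $y''$ those with $\eta_H$. For $|\alpha|\le d+9$ we claim that
\begin{equation}\label{yb}
|Z^\alpha y'|\lessapprox b\sum_\pm\jp{\tau\pm T_0}^{-1},\qquad\|Z^\alpha y''\|_{L^4_{x,\tau}}\lessapprox bR^{-1/4},\qquad\|\varrho Z^\alpha y\|_2\lessapprox b\jp\tau^{1/2}R^{-3/2}.
\end{equation}
The first bound is the dispersive estimate: at the times $\mp T_0$, the two halves of $Z^\alpha y'$ and their Fourier transforms have $L^1$ norms $\lessapprox b$. The second follows from~\eqref{eta}, the Strichartz estimate in $L^4_\tau L_x^{2d/(d-1)}$ and Bernstein's inequality. For the third it is enough to see that $Z^\alpha y$ is negligible where $|x|+|\tau|\le T_0/2$. There the phases $\sqrt s\,x\cdot\nu-(\tau\pm T_0)s$ have $s$-derivative at least $T_0/2$ in modulus. By~\eqref{eta}, each integration by parts in $s$ gains $R^{-\kappa}$.

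\medskip\noindent
{\bf Step 3.} \emph{The moments of the free wave.}

For $m\le K+1$ let $M_H^0(\tau)=\int e^{i\tau\Delta}w\otimes e^{i\tau\Delta}w:\nabla^2H\,dx$. If $P$ is a homogeneous harmonic polynomial, then $P(\partial_\zeta)(|\zeta|^2g)$ vanishes at $\zeta=0$ for every smooth $g$. So in the Fourier expression of $M_H^0$ we may replace $|\xi\pm\zeta/2|^2$ by $s\pm\xi\cdot\zeta$. We obtain $M^0_H=\int e^{-2i\tau s}f_H^0(s)\,ds$, with
\[
f^0_H(s)=\frac{s^{d/2-1}}{2(2\pi)^d}\int_{|\nu|=1}\sum_{j,k}(\partial_j\partial_kH)(i\partial_\zeta)\Bigl[\widehat w_j(\xi+\tfrac\zeta2)\,\overline{\widehat w_k(\xi-\tfrac\zeta2)}\Bigr]_{\zeta=0}\,d\nu .
\]
Insert~\eqref{defw} and its conjugate. The product of two different summands oscillates in $\theta$ at a rate at least $N$, so its integral is negligible. The diagonal terms of $w^+$ and of $\overline{w^+}$ contribute equally.

Consider a diagonal term. If at least one of the $m$ derivatives falls on an angular factor, it costs $N$ instead of at most $R$. We bound one radial factor in $L^2_s$ and the other in $L^\infty_s$, losing $R^{1/2}$ by Sobolev's inequality. These terms are thus $\lessapprox R^{m-1/2}b^2$ in $L^2_s$.

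If all derivatives fall on the radial factors $e^{-iT_0s}g(s)$ and $e^{iT_0s}h(s)$, they produce $\partial_j\partial_kH(\xi)\{g,h\}$, where
\[
\{g,h\}=(2T_0+i\partial_{s_1}-i\partial_{s_2})^m\,g(s_1)h(s_2)\big|_{s_1=s_2=s}.
\]
The sum over the polarizations $e_k-\nu_k\nu$ gives the trace of $\nabla^2H(\xi)$ on $\nu^\perp$. This trace is $-n(n-1)s^{m/2}H(\nu)$. We are left with
\[
-\frac{n(n-1)}{(2\pi)^d}s^{\frac{m+d-2}2}\int\Phi^2H\sum_{H'}\Bigl(b^2Y_{H'}^2\{\gamma,\gamma\}+bY_{H'}\bigl(\{\gamma,\eta_{H'}\}+\{\eta_{H'},\gamma\}\bigr)+\{\eta_{H'},\eta_{H'}\}\Bigr)d\nu .
\]
Let $H\in\Hc_K$. By~\eqref{ang}, the first and last terms integrate to zero, and only $H'=H$ survives in the middle one. Since $\gamma=1$ on the support of $\eta_H$, the expression equals
\[
c_m\,b\,T_0^m\,s^{(m+d-2)/2}P_m\Bigl(\frac{\partial_s}{2T_0}\Bigr)\eta_H .
\]
Now $P_m\widetilde P_m-1$ is divisible by $X^{K^2}$, and each $\partial_s/T_0$ gains $R^{-\kappa}$ in~\eqref{mol}. So this differs from $\widetilde f_H$ by $\lessapprox R^{m-p-1}$ in $L^2$. We conclude that
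\begin{equation}\label{lin}
\|M_H^0-D_H[\phi]\|_{L^2}\lessapprox R^{m-1/2}b^2\quad(m\le K),\qquad\|M_H^0\|_{L^2}\lessapprox R^{m+1/2}b^2\quad(m=K+1).
\end{equation}
The second bound uses no cancellation.

\medskip\noindent
{\bf Step 4.} \emph{Reduction of the nonlinear problem to three terms.}

It remains to prove that
\begin{equation}\label{goal}
\|M_H[\phi+w]-M_H[\phi]-M_H^0\|_{L^2(\R)}\lessapprox R^{m-1/2}b^2\qquad(m\le K+1).
\end{equation}
Indeed, \eqref{lin} and~\eqref{goal} give (c) and (d) once $c(\delta+1/K_0)\le1/100$ and $R_*$ is large.

Lemma~\ref{loc} applies at scale $R$ to both $\phi$ and $\phi+w$. Also, each $s$-derivative of $f_H^0$ costs at most $R$. So the three functions in~\eqref{goal} are negligible in $L^2$ outside $I=\{|\tau|\le R\Lambda\}$.

Put $L=R\Lambda^5$ and $W=\dv(\chi(x/L)A^H)$. This field is divergence-free and compactly supported. It equals $\nabla H$ for $|x|\le L$, and $|\nabla W|+L|\nabla^2W|\lesssim L^m\lessapprox R^m$. Define
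\[
Q(f,g)=\frac12\int(f\otimes g+g\otimes f):\nabla W\,dx .
\]
Then $Q(v,v)=-\int(\omega v)\cdot W$. By~\eqref{l2}, this differs negligibly from $M_H[\phi]$ on $I$. The same holds for $\phi+w$. Likewise $Q(\dv y,\dv y)$ differs negligibly from $M^0_H$ on $I$, since $\|\jp x^qe^{i\tau\Delta}w\|_2\lesssim(\Lambda(R+|\tau|))^q$.

Let $\psi=\Psi(y_\phi)$. By Cauchy's estimates,
\[
\Psi(y_\phi+y)=\psi+\psi_1+\psi_2+O_\X(\|y\|_\X^3),\qquad\psi_1=\mathcal R_\psi y,\qquad\psi_2=\mathcal R_\psi B(\psi_1,\psi_1).
\]
We have $\|y\|_\X\lessapprox R^{k_0+1}b$, so $\|y\|_\X^3\lessapprox R^{-1}b^2$ if $K_0\ge12k_0+20$. The terms of order three or more in $y$ therefore satisfy~\eqref{goal}. With $v_1=\dv\psi_1$ and $v_2=\dv\psi_2$, we are left with the $L^2(I)$ norms of
\[
Q(v,v_1),\qquad Q(v_1,v_1)-Q(\dv y,\dv y),\qquad Q(v,v_2).
\]

\medskip\noindent
{\bf Step 5.} \emph{The term $Q(v,v_1)$ is negligible.}

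Let a subscript $\theta$ denote the rotation of a tensor field by the angle $\theta$ in the $(x_1,x_2)$-plane. The number $Q(v,v_1)(\tau)$ is unchanged when $(W,\psi,y)$ is replaced by $(W_\theta,\psi_\theta,y_\theta)$.

By~\eqref{l1} at scale $r$, we have $\|\partial_\theta^q\psi_\theta\|_\X\lesssim r^{\delta q}$. By Lemma~\ref{bil}, $\partial_\theta^q\mathcal R_{\psi_\theta}$ has norm $O(r^{\delta q})$ on $\X$. All $\theta$-derivatives of $\nabla W_\theta$ are $O(L^m)$. By~\eqref{defw}, $y_\theta$ is a finite sum of terms $e^{\pm iN_{H,k}\theta}g(\theta)$, where $g$ is periodic and each of its derivatives is $O(1)$ in $\X$.

Since $Q(v,v_1)$ is linear in $y$, it equals, for every $\theta$, a finite sum of terms $e^{\pm iN_{H,k}\theta}h(\theta)$ with $|\partial_\theta^qh|\lesssim L^mr^{\delta q}$. Average over $\theta$ and integrate by parts $q$ times. The result is $O(L^m(r/R)^{\delta q})$, which is negligible.

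\medskip\noindent
{\bf Step 6.} \emph{The wave $\psi_1$ is almost free.}

Put $z=\psi_1-y=2\mathcal R_\psi B(\psi,y)$. By~\eqref{null}, Lemma~\ref{dec} and the last bound in~\eqref{yb},
\[
\|Z^{\le d+6}V(\psi,y)\|_2\lessapprox b\jp\tau^{-1/2}R^{-3/2},\qquad\bigl\||\nabla Z^{\le d+6}\psi||\nabla Z^{\le d+6}y|\bigr\|_2\lessapprox b\jp\tau^{1/2}R^{-3/2}.
\]
Then~\eqref{easy} and~\eqref{emb} give $\|B(\psi,y)\|_{d+5,\Theta_0}\lessapprox bR^{-3/2}$. By~\eqref{res},
\begin{equation}\label{zb}
\|Z^{\le d+5}z(\tau)\|_2\lessapprox b\jp\tau^{1/2}R^{-3/2}.
\end{equation}
Hence $|Q(v_1,v_1)-Q(\dv y,\dv y)|\lessapprox R^{m-1}b^2$ on $I$. This gives the required bound in $L^2(I)$.

\medskip\noindent
{\bf Step 7.} \emph{The term $Q(v,v_2)$.}

Take $\Theta(T)=T^{1/2}(1+T/R)^2$. Write $\psi_1=y'+y''+z$, and use~\eqref{yb}, \eqref{zb} and Sobolev's inequality. We find
\[
\int_{I_T}\bigl\||Z^{\le5}\psi_1|^2\bigr\|_2\,d\tau\lessapprox b^2\Bigl(\frac{T^{1/2}}{R^{1/2}}+\frac{T^{3/2}}{R^{3/2}}+\frac{T^2}{R^3}\Bigr)\lesssim b^2R^{-1/2}\Theta(T).
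\]
The first term accounts for the products $y'y$ and $y''y''$, the second for $zy$, and the third for $zz$. By~\eqref{easy}, \eqref{emb} and~\eqref{res}, $\|\psi_2\|_{3,\Theta}\lessapprox b^2R^{-1/2}$.

Now $v_2=-G\P E$, with $E=V(\psi_1,\psi_1)+2V(\psi,\psi_2)$. By~\eqref{null} and the bound $|Z^{\le3}\psi|\lesssim\jp\tau^{-1}$,
\begin{equation}\label{src}
\int_{I_T}\|\jp xE\|_2\,d\tau\lessapprox b^2R^{-1/2}\Theta(T).
\end{equation}
We claim that, for $\tau\in I$,
\begin{equation}\label{pair}
L^{-m}|Q(v,v_2)(\tau)|\lesssim\frac1{\jp\tau}\int_{|\sigma|\le|\tau|}\|\jp xE\|_2\,d\sigma+\frac1{\jp\tau^{1/2}}\int\frac{\|\jp xE\|_2}{\jp{\tau-\sigma}^{10}}\,d\sigma .
\end{equation}
Recall from Lemma~\ref{dec} that $\|v\|_2+\|Jv\|_2\lesssim1$. The claim is clear for $|\tau|\le1$, so let $|\tau|\ge1$.

For the high frequencies, write $(1-\chi(D))\P E=\sum_j\partial_jE_j$, with $E_j=\partial_j\Delta^{-1}(1-\chi(D))\P E$. Then $\|\jp xE_j\|_2\lesssim\|\jp xE\|_2$. Let $g=e^{i(\tau-\sigma)\Delta}E_j(\sigma)$ and $J'=x+2i(\tau-\sigma)\nabla$, so that $\|J'g\|_2=\|xE_j(\sigma)\|_2$. If $h$ is an entry of $\nabla W$, an integration by parts gives, componentwise,
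\[
2i(2\tau-\sigma)\int h\,v\,\partial_jg=\int h\,v\,J'_jg-\int h\,(J_jv)\,g-2i\tau\int(\partial_jh)\,v\,g .
\]
Since $|\tau|\le L$, the right-hand side is $O(L^m\|\jp xE(\sigma)\|_2)$. Since $\sigma$ lies between $0$ and $\tau$, we have $|2\tau-\sigma|\ge|\tau|$. This yields the first term of~\eqref{pair}.

For the low frequencies, apply the Hardy inequality $\||x|^{-1/2}f\|_2^2\lesssim\|f\|_2\|\nabla f\|_2$ to $e^{-i|x|^2/4\tau}v$. It gives $\|\jp x^{-1/2}v\|_2\lesssim\jp\tau^{-1/2}$. The projector $\P$ is bounded on $L^2(\jp x\,dx)$, because $\jp x$ is an $A_2$ weight. The decay of the kernel of $G_{\rm lo}$ then yields the second term of~\eqref{pair}.

By~\eqref{src}, \eqref{pair} and Young's inequality,
\[
\|Q(v,v_2)\|_{L^2(I\cap I_T)}\lessapprox R^mT^{-1/2}\,b^2R^{-1/2}\Theta(T)\lessapprox R^{m-1/2}b^2
\]
for each of the $O(\log R)$ sets $I_T$ that meet $I$. This proves~\eqref{goal} and the lemma.
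\end{proof}

\subsection{End of the proof of Theorems~\ref{th1} and~\ref{th2}}

\noindent
{\bf Step 1.} \emph{Removing all the defects.}

We apply Lemma~\ref{step} in stages $K=K_0,K_0+1,\dots$. In stage $K$ we use the constants $C_\alpha=\max_{K_0\le K'\le K}C_{K',\alpha}$. Let $R_*(K)$ be the corresponding threshold, enlarged so that $R\ge2r$ whenever $r\ge R_*(K)$.

Start with $\phi=0$, $K=K_0$, $p=K_0/2$ and $r=\max(R_*(K_0),1/\epsilon_0)$. Then~\eqref{hyp} holds for all small enough $\epsilon$. One application of the lemma replaces
\[
(\phi,\ r,\ p)\qquad\text{by}\qquad\bigl(\phi+w,\ R,\ \min(p+\tfrac18,K)\bigr).
\]
By (c), this preserves~\eqref{hyp}. The successive values of $R$ at least double, so $\sum R^{-1}\le\epsilon_0$ over the whole construction. The costs $\Lambda,N,R$ never decrease. By (a), admissibility is therefore preserved as well.

After finitely many applications we have $p=K$. From then on, by (d), each application changes the defects with $m=K+1$ by at most $R^2$ in $L^2$. We continue until these defects have norm at most $r^3$ and $r\ge R_*(K+1)$. We then pass to stage $K+1$, replacing $r$ by $\tilde r=r^{(1+1/K)^2}$ and $p$ by $(K+1)/2$. The number $r^\kappa$ is unchanged, so $\phi$ remains admissible. Condition~\eqref{hyp} holds in the new stage, because $r^{m-K}\le\tilde r^{\,m-(K+1)/2}$ and $r^3\le\tilde r^{\,(K+1)/2}$.

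By (b), the seeds converge in $\Sc$ to a seed $\phi$. Let $R_1$ be the first value of $R$. The first correction has $L^2$ norm at least $R_1^{-K_0/4+1/9}$. All later ones have $p\ge K_0/2+1/8$, so their norms add up to at most $R_1^{-K_0/4+1/7-1/16}$, which is smaller. Hence $\phi\ne0$.

Along the sequence, $\psi$ converges in $\X$. For fixed $\tau$, the vorticities are bounded in every weighted $L^2$ space, by Lemma~\ref{loc} with $\Lambda=N=R=1$. So the $M_H$ converge pointwise. For fixed $H$, the right-hand side of~\eqref{hyp} tends to zero. Thus $D_H[\phi]=0$ for all $H\in\Hc$. Both $\mu_H[\phi](\tau)$ and $F_H(i\tau)$ vanish at infinity, so
\begin{equation}\label{bdry}
\mu_H[\phi](\tau)=\epsilon F_H(i\tau)\qquad(H\in\Hc,\ \tau\in\R).
\end{equation}
For linear $H$, the moment $\mu_H$ is constant and has spectrum $\ge1$, so it is zero.

\medskip\noindent
{\bf Step 2.} \emph{Returning to real time.}

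The field $v$ of the limit seed is not zero, since otherwise~\eqref{IE} would give $\dv y_\phi=0$. It has spectrum $\ge1$, and it is bounded in every $H^l$, as are its $\tau$-derivatives. Its Poisson integral $u(t)$ is therefore holomorphic in $\re t>0$ and smooth up to the boundary. We have $u(i\tau)=v(\tau)$ and $\|u(t)\|_{H^l}\le C_le^{-\re t}$.

The function $\partial_tu-\Delta u+\P\nabla\cdot(u\otimes u)$ is bounded and holomorphic, and it vanishes on the imaginary axis. So it vanishes identically. Since $\overline{v(\tau)}=v(-\tau)$, the field $u(t)$ is real for $t\ge0$. Thus $u$ is a nonzero global strong solution.

Apply the Phragm\'en--Lindel\"of principle to the bounded $L^2$-valued function
\[
(1+t)^{-q}\min(\jp x,A)^q\,\partial^\beta\omega(t),
\]
use~\eqref{l2} on the boundary, and let $A\to\infty$. We obtain $\omega(t)\in\Sc$, with seminorms of polynomial growth in $|t|$. So the moments $\mu_H(t)$ are holomorphic, of polynomial growth, and continuous up to the boundary. By~\eqref{bdry}, $\mu_H(t)=\epsilon F_H(t)$ for $t\ge0$, and the moments of degree one vanish. Theorem~\ref{th2} now follows from Lemma~\ref{far}.

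\medskip\noindent
{\bf Step 3.} \emph{Choosing the far field.}

In Theorem~\ref{th1}, (iii) obviously implies (i), and we have seen that (i) implies (ii). Assume (ii). If $\T=(0,\infty)$, apply Theorem~\ref{th2} with all $F_H=0$. Otherwise put
\[
F(t)=e^{-3t-\sqrt t-1/\sqrt t}\,\Pi(t),\qquad\Pi(t)=\prod_{s\in\T,\ s\le1}\frac{t-s}{t+s}\ \prod_{s\in\T,\ s>1}\frac{s-t}{s+t}.
\]
By~\eqref{bla}, the product converges on $\mathbb C\setminus(-\infty,0]$. It is bounded by $1$ for $\re t\ge0$, it is real for $t>0$, and its zero set is $\T$. Moreover $\Pi'/\Pi=\sum_{s\in\T}2s/(t^2-s^2)$, and $s/(s^2+\tau^2)\le(1+\tau^{-2})s/(1+s^2)$. So each derivative of $\Pi(i\tau)$ is bounded by a polynomial in $1/|\tau|$.

It follows that $F(i\tau)$ belongs to $\Sc(\R)$ and that $F(0)=0$. By the Paley--Wiener theorem, $F$ is the Laplace transform of a real Schwartz function supported in $[3,\infty)$.

We may assume that $\Hc$ contains a multiple $H_0$ of $dx_1^2-|x|^2$. Apply Theorem~\ref{th2} with $\epsilon>0$, $F_{H_0}=F$, and all other $F_H=0$. Then $u(\cdot,t)\in\Sc$ for $t\in\T\cup\{0\}$, and for every $t\ge0$ and every $q$,
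\[
u(x,t)=\epsilon F(t)\,U_{H_0}(x)+O(|x|^{-q}).
\]
The field $U_{H_0}$ is homogeneous of degree $-d-1$, and it has no zero. Indeed, its radial component vanishes only where $H_0=0$, and there it is a nonzero multiple of $\nabla H_0\ne0$. This gives the two-sided bound in (iii) and completes the proof of Theorem~\ref{th1}.\hfill$\Box$

\subsection{Examples}

For the finite sets $\{t_1,\dots,t_N\}$ considered in~\cite{B09}, one can simply take
\[
F(t)=t\prod_{i=1}^N(t-t_i)\int e^{-\lambda t}f(\lambda)\,d\lambda,
\]
where $f\in C_0^\infty(3,4)$ is nonnegative and not zero.

There is a flow that returns to the Schwartz class exactly at the times $k^2$ and $k^{-2}$, $k=1,2,\dots$. On the other hand, a global strong solution with datum in $\Sc$ that concentrates at all the times $k$, or at all the times $1/k$, is $O(|x|^{-d-2})$ at every time.

\begin{remark}
The rate can also vary with the time. Let $\T_2\supset\T_3\supset\cdots$ satisfy~\eqref{bla}. In each degree $n$, let one $F_H$ be the function $F$ built above from $\T_n$, and let the others be zero. Theorem~\ref{th2} gives a flow with datum in $\Sc$ such that, for $t>0$, we have $u(x,t)=O(|x|^{-d-n})$ if and only if $t\in\T_n$.
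\end{remark}

\begin{remark}
Our flows are small, and they are obtained by a limiting process. The questions of~\cite{B09} on large data and on the Euler equations are not addressed here.
\end{remark}

\end{document}
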